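# Strong convergence of SYK matrices to q-Gaussians, and faithfulness of the Fock representation for all |q| < 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that independent double-scaled SYK matrices converge strongly, almost surely, to a $q$-Gaussian family. Every $q\in(-1,1)$ occurs. For matrices of size $n$, the polynomials may have matrix coefficients of dimension $\exp\exp(o(\sqrt{\log n}))$. We give explicit models with the same range for mixed $q_{ij}$-Gaussians. One ingredient is a proof that the Fock representation of the universal C\*-algebra of the $q$-commutation relations is faithful for all $|q|<1$. This also removes the restriction $|q|<\sqrt2-1$ from the main theorem of Caspers and Chen.

## 1. Introduction

Call a real symmetric $r\times r$ matrix $Q=(q_{ij})$ *admissible* if $\max|q_{ij}|<1$. The creation operators on the Fock space of Bożejko and Speicher [BS] satisfy
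$$\ell_i^*\ell_j=\delta_{ij}+q_{ij}\ell_j\ell_i^*,\qquad \ell_i^*\Omega=0. \tag{1.1}$$
The *$Q$-Gaussian family* is $s=(\ell_i+\ell_i^*)_{i\le r}$. The vacuum state $\tau$ is a faithful trace on $C^*(s)$ [BS]. When all $q_{ij}=q$, this is the $q$-Gaussian family.

Let $\mathscr P(d,D)$ be the set of nonzero polynomials $P=\sum_{|w|\le d}B_w\otimes x_w$ in $r$ noncommuting self-adjoint variables, with $B_w\in M_D(\mathbb C)$. We write $\operatorname{tr}$ for the normalized trace.

### Previous results

* Caspers and Chen [CC, Theorem 6.11] construct strongly convergent matrix models for $q$-Gaussians when $|q|<\sqrt2-1$. Convergence is in probability, and the matrix sizes $n_k$ come from a diagonal argument. Coefficient dimensions up to some $D_k\in(n_k,n_k^2]$ are allowed.
* Davis [Da, Theorem 13.1] constructs, for every admissible $Q$, Gaussian matrices that converge strongly almost surely along a suitable sequence of dimensions. He deduces the MF property for all $|q|<1$. For $|q|\ge\sqrt2-1$, I know of no result that allows coefficients as large as the matrices.
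* For SYK matrices, convergence in moments is known [FTW, PS, LS]. He [He], building on Basu, Kothari and Midha [BKM], found the limiting norm of a single double-scaled SYK matrix of even order. For Kikuchi matrices, Bandeira et al. [BKNPW] prove strong convergence to one $q$-Gaussian and conjecture the multivariable statement.
* The restriction in [CC] comes from the universal C\*-algebra of the $q$-relations. Its Fock representation is faithful for $|q|<\sqrt2-1$ by Jørgensen, Schmitt and Werner [JSW1]. For larger $|q|$ this was expected but open [Ku, CC]. Kuzmin [Ku] showed that the *image* of the Fock representation is the Cuntz–Toeplitz algebra for all $|q|<1$.

### New results

**Definition.** Random $r$-tuples $X^N$ of Hermitian $n_N\times n_N$ matrices *converge to $s$ at scale $m_N$* if the following hold.

**(a)** Almost surely, $\operatorname{tr}P(X^N)\to\tau(P(s))$ for every scalar polynomial $P$.

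**(b)** Almost surely, for every $d$,
$$\liminf_{N}\ \inf_{D\ge1}\ \inf_{P\in\mathscr P(d,D)}\frac{\|P(X^N)\|}{\|P(s)\|}\ge1 .$$

**(c)** For all $d\ge 1$ and $\eta>0$ there are $c>0$ and $N_0$ such that, for all $N\ge N_0$, $D\ge1$ and $P\in\mathscr P(d,D)$,
$$\mathbb P\big(\|P(X^N)\|>(1+\eta)\|P(s)\|\big)\le D\,n_N\,e^{-cm_N}.$$

Let $N$ be even, and let $\psi_1,\dots,\psi_N$ be anticommuting Hermitian unitaries of size $n_N=2^{N/2}$. For $I=\{i_1<\dots<i_p\}$ put $\psi_I=\mathrm i^{p(p-1)/2}\psi_{i_1}\cdots\psi_{i_p}$. Independent *SYK matrices* of orders $p_1,\dots,p_r$ are
$$X_i^N=\binom N{p_i}^{-1/2}\sum_{|I|=p_i}g_{i,I}\,\psi_I ,$$
where the $g_{i,I}$ are independent standard real Gaussians.

**Theorem A.** *Suppose each $p_i=p_i(N)\le N/2$ has fixed parity and $p_i/\sqrt N\to\lambda_i\in(0,\infty]$. Put*
$$q_{ij}=(-1)^{p_ip_j}e^{-2\lambda_i\lambda_j},\qquad p=\min_i p_i .$$
*Then $X^N$ converges to the $Q$-Gaussian family at every scale $m_N=e^{o(p)}$. In particular, if $D_N\le\exp(e^{o(p)})$, then for every $d$ and every deterministic sequence $P_N\in\mathscr P(d,D_N)$,*
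$$\frac{\|P_N(X^N)\|}{\|P_N(s)\|}\longrightarrow1\quad\text{almost surely.} \tag{1.2}$$

Taking all $p_i$ equal gives every $q\in(-1,1)$. The range of $D_N$ includes $\exp((\log n_N)^a)$ for every fixed $a$. For large $r$, the condition $\log\log D_N=o(p)$ cannot be relaxed to $O(p\log N)$; see Proposition 7.1.

**Theorem B.** *For every admissible $Q$ there are explicit independent Gaussian matrices, of size $n_N\le2^{r^2N}$, that converge to the $Q$-Gaussian family at every scale $m_N=e^{o(\sqrt N)}$. They satisfy (1.2) whenever $D_N\le\exp(e^{o(\sqrt N)})$.*

The operator-algebraic input holds for the braided Wick algebras of [BS, JSW2]. Let $H=\mathbb C^r$, and let $T=T^*$ act on $H\otimes H$. Write $T_k$ for $T$ acting on tensor legs $k,k+1$. Assume
$$T_1T_2T_1=T_2T_1T_2,\qquad \|T\|<1 .$$
A *$T$-family* is a tuple of bounded operators $a_1,\dots,a_r$ on a Hilbert space $\mathcal H$ whose row operator $A:H\otimes\mathcal H\to\mathcal H$, $A(e_i\otimes\xi)=a_i\xi$, satisfies
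$$A^*A=1+(1\otimes A)(T\otimes1)(1\otimes A^*). \tag{1.3}$$
For $T(e_j\otimes e_i)=q_{ij}e_i\otimes e_j$, this says $a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*$.

By (1.3), $\|A\|^2\le(1-\|T\|)^{-1}$. So there is a universal unital C\*-algebra $\mathcal T^u$ generated by a $T$-family. Let $\mathcal T=C^*(\ell_1,\dots,\ell_r)$ be its image in the Fock representation, which is recalled in Section 2.

**Theorem C.** *For every unital C\*-algebra $\mathcal B$, the canonical map*
$$\Phi:\mathcal T^u\otimes_{\max}\mathcal B\to\mathcal T\otimes_{\min}\mathcal B$$
*is an isomorphism. Thus the Fock representation is faithful, and $\mathcal T$ is nuclear.*

**Corollary D.** *For every $q\in(-1,1)$, the conclusions of [CC, Theorem 6.11] hold for the Erdős–Rényi model constructed there. Moreover, the universal C\*-algebra of the $q$-relations is isomorphic to the Cuntz–Toeplitz algebra.*

Indeed, the only hypothesis on $q$ in [CC, Theorem 6.11] is faithfulness of the Fock representation. The second assertion follows from Theorem C and Kuzmin's theorem.

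The proofs give no explicit bound on $N_0$ in (c). At $q=0$, GUE matrices allow the larger coefficient range $e^{o(n)}$ [CGH], which I do not improve.

**Method.** Passing from approximate relations to norm bounds through an ultraproduct follows [CC], which credits [Sh]. The twisted Fock space description of SYK moments comes from [BKM]. There are two new steps. One is the proof of Theorem C. The other is Proposition 4.1, which shows that the SYK creation operators nearly satisfy (1.1) on states with up to $e^{o(p)}$ particles. The direct estimate reaches only $o(\sqrt N)$ particles in the double-scaled regime, whereas the moment method needs many more than $N$.

## 2. Proof of Theorem C

In this section $n$ is a tensor degree, and $1_n$ is the identity of $H^{\otimes n}$. Operators built from the $T_k$ act on the leading tensor legs. Fix $\kappa\in(0,1)$ with $\|T\|\le\kappa$.

### 2.1. The Fock space

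Put $U_0=1$, $G_0=1$, and
$$U_k=T_k\cdots T_1,\qquad R_n=U_0+\dots+U_{n-1},\qquad G_n=R_n(1_1\otimes G_{n-1}).$$
We use the following facts from [BS]. The operator $G_n$ is positive and invertible. Let $F_n$ be $H^{\otimes n}$ with inner product $\langle G_n\cdot,\cdot\rangle$. Then $\ell_i\zeta=e_i\otimes\zeta$ defines a $T$-family on $F=\bigoplus_{n\ge0}F_n$.

The braid relation gives $T_jU_n=U_nT_{j+1}$ for $1\le j<n$. Since $G_n$ is a polynomial in $T_1,\dots,T_{n-1}$,
$$(G_n\otimes1_1)U_n=U_n(1_1\otimes G_n). \tag{2.1}$$

The next estimate is known. The factorization in its proof goes back to Zagier [Za].

**Lemma 2.1.** *There is $C$ such that $\|G_n\|\le C^n$ and $\|G_n^{-1}\|\le C^n$ for all $n$.*

*Proof.* Let $n\ge2$ and $U=U_{n-1}$. For $0\le k\le n-2$ we have $U_kUT_1=UU_{k+1}$. Summing over $k$ gives $R_{n-1}UT_1=U(R_n-1)$. Since $R_n=R_{n-1}+U$,
$$(1-U)R_n=R_{n-1}(1-UT_1).$$
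Hence $\|R_n^{-1}\|\le\frac{1+\kappa^{n-1}}{1-\kappa^n}\|R_{n-1}^{-1}\|$, and so $\sup_n\|R_n^{-1}\|<\infty$. Also $\|R_n\|\le(1-\kappa)^{-1}$. Now use the recursion for $G_n$. ∎

### 2.2. Approximate intertwiners

Let $(a_i)$ be any $T$-family on $\mathcal H$. Define $V_n:\mathcal H\to H^{\otimes n}\otimes\mathcal H$ by
$$V_0=1,\qquad V_{n+1}=(1_n\otimes A^*)V_n=(1_1\otimes V_n)A^* .$$
For a word $\mu$ of length $n$ we have $V_n^*(e_\mu\otimes\xi)=a_\mu\xi$, where $a_\mu=a_{\mu_1}\cdots a_{\mu_n}$. We claim that for $n\ge1$,
$$V_nA=R_n(1_1\otimes V_{n-1})+(1_n\otimes A)\,U_n\,(1_1\otimes V_n). \tag{2.2}$$
For $n=1$ this is (1.3). For the inductive step, multiply on the left by $1_n\otimes A^*$. The first term becomes $R_n(1_1\otimes V_n)$. By (1.3), the second becomes
$$U_n(1_1\otimes V_n)+(1_{n+1}\otimes A)\,T_{n+1}U_n\,(1_1\otimes V_{n+1}).$$
Their sum is the right side of (2.2) for $n+1$.

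Put $W_n=G_n^{-1}V_n$ and $W_{-1}=0$. By (2.1) and (2.2), for $n\ge0$,
$$W_nA=1_1\otimes W_{n-1}+(1_n\otimes A)\,U_n\,(1_1\otimes W_n). \tag{2.3}$$

Regard $W_n$ as a map into $F_n\otimes\mathcal H$. Then (2.3) reads
$$W_na_i=(\ell_i\otimes1)W_{n-1}+E_{i,n}W_n,\qquad \|E_{i,n}\|\le\kappa^n\|A\|, \tag{2.4}$$
where $E_{i,n}\zeta=(1_n\otimes A)U_n(e_i\otimes\zeta)$. The norm bound is clear on $H^{\otimes n}\otimes\mathcal H$. It also holds on $F_n\otimes\mathcal H$, because $E_{i,n}$ commutes with $G_n$ by (2.1).

The adjoint of $W_n:\mathcal H\to F_n\otimes\mathcal H$ is the map $e_\mu\otimes\xi\mapsto a_\mu\xi$. These maps intertwine $\ell_i\otimes 1$ with $a_i$. Taking adjoints,
$$W_na_i^*=(\ell_i^*\otimes1)W_{n+1}. \tag{2.5}$$

Let $\mathcal K=\ker A^*$. For $\xi\in\mathcal K$, induction with (2.4) shows that $W_na_\mu\xi$ is $0$ if $n>|\mu|$, and is $e_\mu\otimes\xi$ if $n=|\mu|$. Therefore $e_\mu\otimes\xi\mapsto a_\mu\xi$ is an isometry $F\otimes\mathcal K\to\mathcal H$. Its range is invariant under the $a_i$, and under the $a_i^*$ by (1.3). This gives the usual Wold decomposition into reducing subspaces,
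$$\mathcal H\cong(F\otimes\mathcal K)\oplus\mathcal H'. \tag{2.6}$$
On the first summand $a_i=\ell_i\otimes1$. On the second, $A^*$ is injective.

**Lemma 2.2.** *If $A^*$ is injective, there is $C_0\geq 1$ such that, for all $n$ and $\xi$,*
$$C_0^{-n}\|\xi\|\le\|W_n\xi\|_{F_n\otimes\mathcal H}\le C_0^n\|\xi\|.$$

*Proof.* We use a series modelled on the antipode of a braided tensor algebra. Define $\Theta_n$ on $H^{\otimes n}$ by $\Theta_0=1$ and $\Theta_{n+1}=(\Theta_n\otimes1_1)U_n$. Then $\|\Theta_n\|\le\kappa^{n(n-1)/2}$. By Lemma 2.1,
$$\Xi=\sum_{n\ge0}(-1)^nV_n^*\Theta_nW_n$$
converges in norm.

Put $Y_0=0$ and $Y_n=V_n^*\Theta_n(1_1\otimes W_{n-1})$. Since $V_n^*(1_n\otimes A)=V_{n+1}^*$, equation (2.3) gives
$$V_n^*\Theta_nW_nA=Y_n+Y_{n+1}.$$
As $\|Y_n\|\to0$, the series for $\Xi A$ telescopes to $0$. The range of $A$ is dense, so $\Xi=0$.

The term $n=0$ of $\Xi$ is $1$, and every other term ends in $A^*$. Thus $1=YA^*$, where
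$$Y=-\sum_{n\ge1}(-1)^nV_n^*\Theta_nG_n^{-1}(1_1\otimes V_{n-1})$$
is bounded. It follows that $\|Y\|^{-n}\|\xi\|\le\|V_n\xi\|\le\|A\|^n\|\xi\|$. Finally, $\|W_n\xi\|_{F_n\otimes\mathcal H}=\|G_n^{-1/2}V_n\xi\|$, and Lemma 2.1 applies. ∎

### 2.3. Conclusion of the proof

The map $\Phi$ is surjective. It is equivariant for the circle actions that multiply the generators $a_i$ and $\ell_i$ by $z$ and fix $\mathcal B$. Averaging over the circle is a faithful conditional expectation. So it suffices to show that $\Phi$ is isometric on the fixed-point algebra.

That algebra is the closure of the finite sums $y=\sum_w w\otimes b_w$ in which each word $w$ has equally many starred and unstarred letters. Suppose $\|\Phi(y)\|<\|y\|$ for such a sum. Put $x=y^*y$ and $\lambda=\|x\|>\|\Phi(x)\|$. Let $d\ge1$ bound the lengths of the words in $x$.

The GNS representation of a state that takes the value $\lambda$ at $x$ contains a unit vector $\xi$ with $x\xi=\lambda\xi$. Decompose this representation as in (2.6). The algebra $\mathcal B$ commutes with all $a_i$ and $a_i^*$. It therefore preserves $\mathcal K$ and both summands, and $b\in\mathcal B$ acts on the first summand as $1\otimes b|_{\mathcal K}$. So $x$ has norm at most $\|\Phi(x)\|<\lambda$ on that summand, and $\xi\in\mathcal H'$.

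Restrict to $\mathcal H'$, and put $u_n=\|W_n\xi\|_{F_n\otimes\mathcal H'}$. By Lemma 2.2,
$$C_0^{-n}\le u_n\le C_0^n. \tag{2.7}$$

For $n\ge d$, move $W_n$ through each word of $x$, using (2.4), (2.5) and $W_nb=(1\otimes b)W_n$. The terms containing no factor $E_{i,n'}$ add up to $x_FW_n$, where $x_F$ is $\Phi(x)$ represented on $F\otimes\mathcal H'$. Each remaining term is a product of at most $d+1$ uniformly bounded operators, followed by some $W_{n+j}$ with $|j|\le d$. At least one of these operators is an $E_{i,n'}$ with $n'\ge n-d$. The number of terms does not depend on $n$.

Apply this expansion to $\xi$. Since $\|x_F\|\le\|\Phi(x)\|<\lambda$, there is $C_1$ such that
$$u_n\le C_1\kappa^n\max_{|j|\le d}u_{n+j}\qquad(n\ge d).$$
Start at $n=2dk$ and use this inequality $k$ times. All indices stay in $[dk,3dk]$, so (2.7) gives
$$C_0^{-2dk}\le u_{2dk}\le C_1^k\,\kappa^{dk^2}\,C_0^{3dk}.$$
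This is false for large $k$. Theorem C follows. ∎

## 3. Approximate relations give norm bounds

From now on $Q$ is admissible and $\kappa=\max|q_{ij}|$. The monomials $s_w$ are linearly independent, because the top-degree component of $s_w\Omega$ is $e_w$. Bounded functionals are completely bounded, so there is $C_d$, independent of $D$, such that
$$\|B_w\|\le C_d\|P(s)\|\qquad\text{for }P=\textstyle\sum_w B_w\otimes x_w\in\mathscr P(d,D). \tag{3.1}$$

**Lemma 3.1.** *Given $Q$, $d$ and $\eta>0$, there are $\varepsilon>0$ and an integer $t$ with the following property. Let $(\mathcal H_k)_{k\ge0}$ be Hilbert spaces. Let $L_i:\mathcal H_k\to\mathcal H_{k+1}$ be bounded for each $k$, and set $L_i^*=0$ on $\mathcal H_0$. Suppose that*
$$\big\|(L_i^*L_j-\delta_{ij}-q_{ij}L_jL_i^*)|_{\mathcal H_k}\big\|\le\varepsilon\qquad(i,j\le r,\ k\le m). \tag{3.2}$$
*Then, for all $D$, all $P\in\mathscr P(d,D)$ and all $\xi\in\mathbb C^D\otimes\bigoplus_{k\le m-t}\mathcal H_k$,*
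$$\|P(L+L^*)\xi\|\le(1+\eta)\|P(s)\|\,\|\xi\|.$$

*Proof.* If $\varepsilon\le1$, then (3.2) gives $\|L_i|_{\mathcal H_k}\|^2\le2+\kappa\|L_i|_{\mathcal H_{k-1}}\|^2$, where $\mathcal H_{-1}=0$. Hence
$$\|L_i|_{\mathcal H_k}\|^2\le2/(1-\kappa)\qquad(k\le m). \tag{3.3}$$
When $t\ge d$, redefining $L_i=0$ on levels above $m$ changes neither the hypothesis nor the conclusion. So we may assume that the $L_i$ are uniformly bounded.

Suppose the lemma fails. Choose counterexamples indexed by $\nu$, with $\varepsilon_\nu\to0$, $t_\nu\to\infty$, $\|P_\nu(s)\|=1$ and $\|\xi_\nu\|=1$. Form the Hilbert space ultraproduct of the spaces $\mathbb C^{D_\nu}\otimes\bigoplus_k\mathcal H_k^\nu$ along a free ultrafilter. The operators $a_i=(1\otimes L_i^\nu)_\nu$ act on it and commute with the action of $\mathcal B=\prod_\nu M_{D_\nu}$.

Consider the vectors represented by sequences supported in levels at most $m_\nu-t_\nu+j$, for some $j$ independent of $\nu$. Their closed span contains $(\xi_\nu)$ and is invariant under $a_i$, $a_i^*$ and $\mathcal B$. On this subspace $a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*$ holds exactly.

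By (3.1), the coefficient sequences $b_w=(B_w^\nu)_\nu$ belong to $\mathcal B$. Theorem C now gives, along the ultrafilter,
$$1+\eta\le\lim_\nu\|P_\nu(L^\nu+L^{\nu*})\xi_\nu\|\le\Big\|\sum_w s_w\otimes b_w\Big\|_{\min}=\sup_\nu\|P_\nu(s)\|=1.$$
This is a contradiction. ∎

## 4. Gaussian sums of commuting or anticommuting unitaries

A *sign system* in $M_n$ is a family of Hermitian unitaries $u_\alpha$, indexed by a finite set $\mathcal A=\mathcal A_1\sqcup\dots\sqcup\mathcal A_r$, such that:

* $u_\alpha u_\beta=\chi(\alpha,\beta)u_\beta u_\alpha$ with $\chi(\alpha,\beta)\in\{\pm1\}$;
* $\operatorname{tr}(u_\alpha u_\beta)=0$ for distinct $\alpha,\beta$ in the same $\mathcal A_i$.

Put $K_i=|\mathcal A_i|\geq 1$. With independent standard Gaussians $g_\alpha$, the associated random matrices are
$$X_i=K_i^{-1/2}\sum_{\alpha\in\mathcal A_i}g_\alpha u_\alpha .$$

We use three parameters.

* $\hat q_{ij}$ is the average of $\chi$ over $\mathcal A_i\times\mathcal A_j$.
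* $\gamma=\max_{i,j}\|M^{ij}\|$. Here $M^{ij}$ is the $\mathcal A\times\mathcal A$ matrix with entries
$$M^{ij}(\beta,\alpha)=\frac{\chi(\alpha,\beta)-\hat q_{ij}}{\sqrt{K_iK_j}}\qquad(\alpha\in\mathcal A_i,\ \beta\in\mathcal A_j),$$
and zeros elsewhere.
* $\rho_i(h)$ is the norm of the $\mathcal A_i^h\times\mathcal A_i^h$ matrix with entries $K_i^{-h}\prod_{a,b=1}^h\chi(\alpha_a,\beta_b)$. Note that $\rho_i(h)\le1$.

### 4.1. The twisted Fock space

Define $\sigma(e_\alpha\otimes e_\beta)=\chi(\alpha,\beta)e_\beta\otimes e_\alpha$. Its copies $\sigma_1,\dots,\sigma_{k-1}$ on adjacent legs satisfy the Coxeter relations. They give a unitary representation of the symmetric group $S_k$ on $\ell^2(\mathcal A)^{\otimes k}$. Let $\mathcal H_k$ be the space of invariant vectors and $\Pi_k$ the projection onto it. Let $\mathcal H_0=\mathbb C\Omega$.

For $\xi\in\mathcal H_k$, set $b_\alpha\xi=\sqrt{k+1}\,\Pi_{k+1}(e_\alpha\otimes\xi)$. Writing $\xi=\sum_\alpha e_\alpha\otimes\xi_\alpha$, we have $b_\alpha^*\xi=\sqrt k\,\xi_\alpha$. Splitting $S_{k+1}$ into the two double cosets of $S_k$ gives
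$$(k+1)\Pi_{k+1}=(1\otimes\Pi_k)(1+k\sigma_1)(1\otimes\Pi_k).$$
It follows that
$$b_\alpha^*b_\beta=\delta_{\alpha\beta}+\chi(\alpha,\beta)b_\beta b_\alpha^* . \tag{4.1}$$

Put $L_i=K_i^{-1/2}\sum_{\alpha\in\mathcal A_i}b_\alpha$. For every scalar polynomial $P$,
$$\mathbb E\operatorname{tr}P(X)=\langle P(L+L^*)\Omega,\Omega\rangle. \tag{4.2}$$
To see this, expand a monomial into sequences of labels. Both sides are sums over pairings that match equal labels, with a factor $\chi(\alpha,\beta)$ for each crossing of pairs labelled $\alpha$ and $\beta$. On the left this follows from Wick's formula and $u_\alpha^2=1$. On the right it follows from (4.1) and $b_\alpha^*\Omega=0$.

Let $\Delta_{ij}=L_i^*L_j-\delta_{ij}-\hat q_{ij}L_jL_i^*$. By (4.1), $\Delta_{ij}=\sum_{\alpha,\beta} M^{ij}(\beta,\alpha)b_\beta b_\alpha^*$. Therefore
$$\langle\Delta_{ij}\xi,\zeta\rangle=k\,\langle(M^{ij}\otimes1)\xi,\zeta\rangle\qquad(\xi,\zeta\in\mathcal H_k). \tag{4.3}$$
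This gives the bound $k\gamma$. We need a much better dependence on $k$.

**Proposition 4.1.** *Let $m\ge2$. Suppose there are integers $1\le h_i\le h$ with $\rho_i(h_i)\le m^{-20h_i}$ for all $i$. Then*
$$\|\Delta_{ij}|_{\mathcal H_k}\|\le12h\gamma+2/m\qquad(i,j\le r,\ k\le m).$$

### 4.2. Two lemmas on projections

**Lemma 4.2.** *Let $E_1,\dots,E_k$ be orthogonal projections, with $k\le m$, and let $h\geq 1$. Suppose $\|E_{t_1}\cdots E_{t_{2h}}\|\le m^{-4h}$ whenever $t_1<\dots<t_{2h}$. Then $\|\sum_tE_t\|\le12h$.*

*Proof.* For $|z|=1$, the ordered product
$$\prod_{t=1}^k\big(1+(z-1)E_t\big)=\sum_{j=0}^k(z-1)^j\Sigma_j,\qquad \Sigma_j=\sum_{t_1<\dots<t_j}E_{t_1}\cdots E_{t_j},$$
is unitary. If $j\ge2h$, each product in $\Sigma_j$ has norm at most $m^{-4h\lfloor j/2h\rfloor}\le m^{-j}$. Hence $\|\Sigma_j\|\le1/j!$ for such $j$.

So on the unit circle the polynomial $f(z)=\sum_{j<2h}(z-1)^j\Sigma_j$ has norm at most $1+\sum_{j\ge2}2^j/j!<6$. Bernstein's inequality states that $\max_{|z|=1}|g'|\le(\deg g)\max_{|z|=1}|g|$ for scalar polynomials $g$. Applying it to the matrix coefficients of $f$ gives $\|\Sigma_1\|=\|f'(1)\|\le12h$. ∎

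**Lemma 4.3.** *Let $E$ be the projection onto the span of orthonormal vectors $f_c\in\ell^2(\mathcal A_i)$, and put $\Lambda=K_i\sum_c\|f_c\|_\infty^2$. On $\ell^2(\mathcal A)^{\otimes k}$ define the projections*
$$E_t=\sigma_{t-1}\cdots\sigma_1(E\otimes1)\sigma_1\cdots\sigma_{t-1}\qquad(1\le t\le k).$$
*If $t_1<\dots<t_{2h}$, then $\|E_{t_1}\cdots E_{t_{2h}}\|\le\Lambda^{2h}\rho_i(h)$.*

*Proof.* For $\alpha,\beta\in\mathcal A^k$, the entry $E_t(\alpha,\beta)$ vanishes unless $\alpha$ and $\beta$ agree outside position $t$. In that case it equals
$$E(\alpha_t,\beta_t)\prod_{v<t}\chi(\beta_v,\alpha_t)\chi(\beta_v,\beta_t). \tag{4.4}$$
So the product is block diagonal with respect to the coordinates outside $\{t_1,\dots,t_{2h}\}$. Fix those coordinates. Since the $t_a$ increase, the $(\alpha,\beta)$ entry of the product is the product of the expressions (4.4) over $t=t_1,\dots,t_{2h}$.

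Signs that depend only on the row or only on the column do not affect the norm. Remove them, and relabel the active positions as $1,\dots,2h$. What remains is the matrix on $\mathcal A_i^{2h}$ with entries
$$\prod_aE(\alpha_a,\beta_a)\prod_{a<b}\chi(\beta_a,\alpha_b).$$
Expand each factor $E(\alpha_a,\beta_a)=\sum_cf_c(\alpha_a)\overline{f_c(\beta_a)}$. In each resulting term, the factors $f_c$ act as diagonal matrices on the left and right. The norm is therefore at most $\Lambda^{2h}\|Z\|$, where
$$Z(\alpha,\beta)=K_i^{-2h}\prod_{a<b}\chi(\beta_a,\alpha_b).$$

Split $Z$ into a $K_i^h\times K_i^h$ array of blocks by fixing $\alpha_1,\dots,\alpha_h$ and $\beta_{h+1},\dots,\beta_{2h}$. Within a block, the factors with $a<b\le h$ depend only on the column. Those with $h<a<b$ depend only on the row. The remaining factors are $\prod_{a\le h<b}\chi(\beta_a,\alpha_b)$. So every block has norm $K_i^{-h}\rho_i(h)$, and $\|Z\|\le\rho_i(h)$. ∎

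### 4.3. Proof of Proposition 4.1

Write $M^{ij}=M'+M''$, where $M'$ is the part of the singular value decomposition with singular values at least $2/m^2$. The contribution of $M''$ to (4.3) has norm at most $2/m$.

The Hilbert–Schmidt norm of $M^{ij}$ is at most $1$, so $M'$ has rank at most $m^4$. The columns of $M^{ij}$ have Euclidean norm at most $2K_i^{-1/2}$. Hence each right singular vector $f_c\in\ell^2(\mathcal A_i)$ of $M'$ satisfies $\|f_c\|_\infty\le m^2K_i^{-1/2}$.

Let $E$ be the projection onto the span of these vectors. Then $\Lambda\le m^8$. By Lemma 4.3, every increasing product of $2h_i$ of the $E_t$ has norm at most $m^{16h_i}\rho_i(h_i)\le m^{-4h_i}$. Vectors $\xi\in\mathcal H_k$ are fixed by all $\sigma_t$, so Lemma 4.2 gives
$$k\|(E\otimes1)\xi\|^2=\sum_{t=1}^k\langle E_t\xi,\xi\rangle\le12h\|\xi\|^2 .$$
The same argument, with $j$ in place of $i$, applies to the projection $E'$ onto the range of $M'$. Since $M'=E'M'E$ and $\|M'\|\le\gamma$,
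$$k\,|\langle(M'\otimes1)\xi,\zeta\rangle|\le12h\gamma\,\|\xi\|\,\|\zeta\|\qquad(\xi,\zeta\in\mathcal H_k).$$
Together with (4.3), this proves the proposition. ∎

## 5. A criterion for strong convergence

**Theorem 5.1.** *Consider a sequence of sign systems, indexed by $N$, such that $(\hat q_{ij})$ converges to an admissible $Q$ and $\sum_N(\min_iK_i)^{-1}<\infty$. Suppose there are integers $m_N\to\infty$ and $h_i=h_i(N)\geq 1$ with*
$$\rho_i(h_i)\le m_N^{-20h_i}\ \text{ for large }N,\qquad \gamma\max_ih_i\to0 .$$
*Then the associated matrices converge to the $Q$-Gaussian family at scale $m_N$.*

*Proof.* By Proposition 4.1, the relations with $\hat q_{ij}$ hold up to $o(1)$ on all levels $k\le m_N$. As in (3.3), the $L_i$ are uniformly bounded on those levels for large $N$. We may therefore replace $\hat q_{ij}$ by $q_{ij}$. So (3.2) holds with $m=m_N$ and $\varepsilon=\varepsilon_N\to0$.

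*Proof of (c).* Take $t$ from Lemma 3.1, applied with $\eta/2$, and let $k=\lfloor(m_N-t)/2d\rfloor$. Write $\operatorname{Tr}$ for the unnormalized trace. By (4.2), for large $N$,
$$\begin{aligned}
\mathbb E\|P(X)\|^{2k}&\le\mathbb E\operatorname{Tr}\,(P^*P)^k(X)\\
&=n_N\sum_{a=1}^D\big\langle(P^*P)^k(L+L^*)\,e_a\otimes\Omega,\ e_a\otimes\Omega\big\rangle\\
&\le Dn_N\big((1+\eta/2)\|P(s)\|\big)^{2k}.
\end{aligned}$$
In the last step, each of the $2k$ factors acts on a vector supported in levels at most $m_N-t$, so Lemma 3.1 applies. Markov's inequality gives (c).

*Proof of (a).* In a vacuum expectation, move all annihilators to the right using (3.2), and bound the errors using (3.3). With (4.2), this shows that $\mathbb E\operatorname{tr}P(X)\to\tau(P(s))$.

For $\alpha\in\mathcal A_i$ we have $\partial_{g_\alpha}\operatorname{tr}P(X)=K_i^{-1/2}\operatorname{tr}(u_\alpha P_i(X))$, where $P_i$ is the $i$-th cyclic derivative of $P$. The Gaussian Poincaré inequality and Bessel's inequality give
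$$\operatorname{Var}\big(\operatorname{tr}P(X)\big)\le\sum_iK_i^{-1}\,\mathbb E\operatorname{tr}|P_i(X)|^2=O\big(1/\min_iK_i\big).$$
This is summable in $N$. Applying Borel–Cantelli to each monomial proves (a).

*Proof of (b).* Work on the event in (a), and first fix $D$. Take $P_N\in\mathscr P(d,D)$ with $\|P_N(s)\|=1$. By (3.1), every subsequence has a further subsequence along which $P_N\to P$, with $\|P(s)\|=1$. Along it, for each $k$,
$$\|P_N(X^N)\|^{2k}\ge\operatorname{tr}|P_N(X^N)|^{2k}\longrightarrow(\operatorname{tr}\otimes\tau)\big(|P(s)|^{2k}\big).$$
Since $\tau$ is faithful, the $2k$-th root of the limit tends to $1$ as $k\to\infty$. This proves (b) for each fixed $D$.

By Theorem C, $C^*(s)$ lies in a nuclear C\*-algebra, so it is exact. We use the following consequence of exactness ([MS, Lemma 5.13], restated as [CC, Lemma 2.1]). For a finite-dimensional subspace $\mathcal E$ of an exact C\*-algebra and $\eta\in(0,1)$, there is $D_0$ such that, for every $D$ and $x\in M_D(\mathcal E)$, some contractions $U,V\in M_{D_0,D}(\mathbb C)$ satisfy $\|UxV^*\|\ge(1-\eta)\|x\|$.

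Take $\mathcal E=\operatorname{span}\{s_w:|w|\le d\}$ and $x=P(s)$. Then $P'=UPV^*$ belongs to $\mathscr P(d,D_0)$, and
$$\frac{\|P(X^N)\|}{\|P(s)\|}\ge(1-\eta)\frac{\|P'(X^N)\|}{\|P'(s)\|}.$$
Apply the case of fixed dimension $D_0$, and let $\eta\to0$. ∎

## 6. Proofs of Theorems A and B

The monomials $\psi_I$ are orthonormal for the trace, and $\psi_I\psi_J=(-1)^{|I||J|-|I\cap J|}\psi_J\psi_I$. So the SYK matrices come from a sign system, with $\mathcal A_i$ a copy of the set of $p_i$-subsets of $\{1,\dots,N\}$. On each $\mathcal A_i\times\mathcal A_j$, the function $\chi$ equals $(-1)^{|I\cap J|}$ up to a constant sign.

**Lemma 6.1.** *Let $N\ge6$ and $1\le p,p'\le N/2$. Consider the signs $(-1)^{|I\cap J|}$ with $|I|=p$ and $|J|=p'$.*

1. *If $p/\sqrt N\to\lambda$ and $p'/\sqrt N\to\lambda'$ in $(0,\infty]$, their average tends to $e^{-2\lambda\lambda'}$.*
2. *Their centered and normalized matrix $M$, defined as in Section 4, satisfies $\|M\|\le(N-1)^{-1/2}$.*
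3. *If $p=p'$ and $1\le h\le N/(2p)$, then $\rho(h)\le(N+1)^h\exp(-p^2h^2/8N)$.*

*Proof.* (1) For uniform $I$ and $J$, the variable $Y=|I\cap J|$ is hypergeometric. If $\lambda$ and $\lambda'$ are finite, its factorial moments $(p)_k(p')_k/(N)_k$ tend to $(\lambda\lambda')^k$. So $Y$ converges to a Poisson variable of mean $\lambda\lambda'$, which gives the claim.

Otherwise, we use that a hypergeometric variable has the law of a sum of independent Bernoulli variables [VM]. If their means are $\pi_a$, then
$$|\mathbb E(-1)^Y|=\prod_a\sqrt{1-4\pi_a(1-\pi_a)}\le e^{-2\operatorname{Var}Y}.$$
Here $\operatorname{Var}Y=\frac{pp'(N-p)(N-p')}{N^2(N-1)}\ge\frac{pp'}{4N}\to\infty$.

(2) The matrix $M^*M$ commutes with $S_N$, annihilates the constants, and has trace at most $1$. In the permutation representation on $p$-sets, the complement of the constants is a sum of irreducibles of dimensions $\binom Nj-\binom N{j-1}\ge N-1$, for $1\le j\le p$. So every nonzero eigenvalue of $M^*M$ has multiplicity at least $N-1$.

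(3) Let $\nu$ be the law of a random subset that contains each site independently with probability $\theta=p/N$. The most likely size is $p$, so $\pi:=\nu(|I|=p)\ge1/(N+1)$. Consider the matrix, indexed by $h$-tuples of arbitrary subsets, with entries
$$\prod_a\sqrt{\nu(I_a)\nu(J_a)}\ \prod_{a,b}(-1)^{|I_a\cap J_b|}.$$
Its submatrix on tuples of $p$-sets has norm $\pi^h\rho(h)$.

The full matrix is the $N$-th tensor power of a single-site matrix indexed by $x,y\in\{0,1\}^h$, whose signs are $(-1)^{|x||y|}$. Grouping indices by the parity of $|x|$ shows that the nonzero eigenvalues of the single-site matrix are those of
$$\begin{pmatrix}1-t&\sqrt{t(1-t)}\\ \sqrt{t(1-t)}&-t\end{pmatrix},\qquad t=\frac{1-(1-2\theta)^h}2\le\frac12 .$$
These eigenvalues satisfy $\mu_1^2+\mu_2^2=1$ and $|\mu_1\mu_2|=2t(1-t)\ge t$. So both have modulus at least $t$, and hence at most $\sqrt{1-t^2}$. Therefore $\pi^h\rho(h)\le e^{-Nt^2/2}$.

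Finally, $2\theta h\le1$ gives $(1-2\theta)^h\le e^{-2\theta h}\le1-\theta h$. So $t\ge\theta h/2$, which proves (3). ∎

**Proof of Theorem A.** Increasing $m_N$ strengthens the conclusion, and $\log N=o(p)$. So we may assume that $m_N\ge N+1$ is an integer. Put
$$h_i=\left\lceil\frac{168\,N\log m_N}{p_i^2}\right\rceil. \tag{6.1}$$
The quantity inside the ceiling is $o(N/p_i)$, and $N/(2p_i)\ge1$. Hence $h_i\le N/(2p_i)$ for large $N$, and $h_i=o(\sqrt N)$. Lemma 6.1 gives
$$\hat q_{ij}\to q_{ij},\qquad \gamma\max_i h_i\to0,\qquad \rho_i(h_i)\le(N+1)^{h_i}m_N^{-21h_i}\le m_N^{-20h_i}.$$
Also $K_i\ge\binom N2$ for large $N$. So Theorem 5.1 applies.

For (1.2), take $m_N=N^2+(\log D_N)^2=e^{o(p)}$. Then $\sum_ND_Nn_Ne^{-cm_N}<\infty$ for every $c>0$. The upper bound follows from (c) and Borel–Cantelli, and the lower bound is (b). ∎

**Proof of Theorem B.** The *product* of two sign systems has index sets $\mathcal A_i\times\mathcal A_i'$ and unitaries $u_\alpha\otimes u'_{\alpha'}$. It is again a sign system. Under this operation the numbers $\hat q_{ij}$ multiply, and so do the numbers $\rho_i(h)$.

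The parameter $\gamma$ is subadditive. Indeed, let $S$ be a normalized sign block $(K_iK_j)^{-1/2}\chi$, and let $S_0$ be the constant matrix with the same average. Both have norm at most $1$, and
$$S\otimes S'-S_0\otimes S_0'=(S-S_0)\otimes S'+S_0\otimes(S'-S_0').$$

For each pair $i\le j$, choose $p_{ij}\le N/2$ with $p_{ij}/\sqrt N\to\lambda_{ij}\in(0,\infty]$, where $e^{-2\lambda_{ij}^2}=|q_{ij}|$. Define one sign system for each pair, as follows. Every index set not mentioned has one element, whose unitary is the identity.

* If $i=j$, let $\mathcal A_i$ index the $\psi_I$ with $|I|=p_{ii}$. Take $p_{ii}$ odd exactly when $q_{ii}<0$.
* If $i<j$, use the Pauli matrices $\mathsf X_x,\mathsf Z_x$ on $N$ qubits. Let $\mathcal A_i$ index the products $\prod_{x\in I}\mathsf X_x$, and let $\mathcal A_j$ index the products $\prod_{x\in J}\mathsf Z_x$, where $|I|=|J|=p_{ij}$. If $q_{ij}<0$, tensor these two families with $\mathsf X$ and $\mathsf Z$, respectively, on one more qubit.

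In the system for $(i,j)$, we have $\chi=1$ outside the blocks $(i,j)$ and $(j,i)$. On those blocks $\chi=\pm(-1)^{|I\cap J|}$, with average tending to $q_{ij}$.

Take the product of all these systems. Its matrix size is at most $2^{r^2N}$. It satisfies $\hat q_{ij}\to q_{ij}$ and $\gamma=O(N^{-1/2})$. Its $\rho_i(h)$ is at most that of the factor $(i,i)$. Choose $h_i$ by (6.1), with $p_{ii}$ in place of $p_i$, and conclude as in Theorem A. ∎

## 7. A limit on the coefficient dimension

The following net argument is in the spirit of Pisier [Pi].

**Proposition 7.1.** *In Theorem A, let all $p_i=p$, so that all $q_{ij}$ equal some $q$. Suppose $r\ge576/(1-|q|)^2$. Then there are deterministic $P_N\in\mathscr P(1,D_N)$ with $\log\log D_N\le p\log N+O(1)$ such that, almost surely,*
$$\liminf_N\frac{\|P_N(X^N)\|}{\|P_N(s)\|}\ge3.$$

*Proof.* Put $b=(1-|q|)^{-1/2}$. By (1.3), the row $(\ell_1,\dots,\ell_r)$ has norm at most $b$. In particular $\|s_i\|\le2b$.

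Consider $r$-tuples $Y$ of real linear combinations of the $\psi_I$ with $|I|=p$, normed by $\max_i\|Y_i\|$. This space has dimension $r\binom Np$. Its ball of radius $3b$ contains a $1/(12b)$-net $\mathcal N$ with $\log|\mathcal N|=O\big(\binom Np\big)$. Put
$$P_N=\bigoplus_{Y\in\mathcal N}\ \sum_i\overline{Y_i}\otimes x_i .$$
Its coefficient dimension $D_N=n_N|\mathcal N|$ satisfies the stated bound. Moreover,
$$\|P_N(s)\|\le2\max_{Y\in\mathcal N}\Big\|\sum_i\overline{Y_i}\otimes\ell_i\Big\|\le6b^2\sqrt r\le r/4 .$$

By Theorem A, almost surely $X^N$ lies in the ball for all large $N$. Let $Y$ be a nearest net point. Testing the corresponding summand on the unit vector $n_N^{-1/2}\sum_ae_a\otimes e_a$ gives
$$\|P_N(X^N)\|\ge\sum_i\operatorname{tr}(Y_iX_i^N)\ge\sum_i\operatorname{tr}\big((X_i^N)^2\big)-\frac r4\longrightarrow\frac{3r}4 .$$
Comparing the two estimates proves the claim. ∎
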